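\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cF}{\mathcal F}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A stable uncertainty principle in prime order]
{A stable uncertainty principle in prime order and sparse recovery via $\ell^q$-minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a prime, and let $S,T\subset\ZZ_N$ satisfy $|S|,|T|\le N/3$ and $|S||T|\le\lambda N$. We prove that a function on $\ZZ_N$ is controlled by its values outside $S$ and its Fourier coefficients outside $T$, with a constant that depends only on $\lambda$. For large $N$ the best constant is exponential in $\lambda$. As a consequence, for fixed $0<q\le1$ and large primes $N$, the number of spikes and sines that $\ell^q$-minimization always separates has exact order $\sqrt{N/q}$.
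\end{abstract}

\maketitle

\section{Introduction and Main Results}

Write $\ZZ_N=\ZZ/N\ZZ$ and $e(u)=e^{2\pi iu}$. The Fourier transform of $f:\ZZ_N\to\CC$ is
$$
\hat f(\xi)=\cF f(\xi)=N^{-1/2}\sum_{y\in\ZZ_N}f(y)e(-y\xi/N).
$$
For a vector $f$ we put $\|f\|_q=(\sum_y|f(y)|^q)^{1/q}$, $0<q<\infty$, and we let $f_S$ be the product of $f$ and the indicator of the set $S$. A vector with at most $s$ nonzero entries is called {\em $s$-sparse}. The letters $c,C$ stand for positive absolute constants which may change from line to line.

\bigskip

We study the inequality
\begin{equation}\label{up}
\|f\|_2\le\kappa\big(\|f_{S^c}\|_2+\|\hat f_{T^c}\|_2\big)\quad\text{for all }f:\ZZ_N\to\CC,
\end{equation}
where $S,T\subset\ZZ_N$. The best constant $\kappa$ measures the stability with which a signal supported in $S$ is determined when the frequencies in $T$ are lost. Two classical results apply to arbitrary sets of given sizes.

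\begin{prop}\label{known}{\rm(\cite{DS,Tao})}
\begin{itemize}
\item[(i)] If $|S||T|<N$, then \eqref{up} holds with $\kappa=2(1-|S||T|/N)^{-1/2}$.
\item[(ii)] If $N$ is prime and $|S|+|T|\le N$, then \eqref{up} holds with some finite $\kappa$.
\end{itemize}
\end{prop}

For $\lambda\ge1$, let $\kappa_N(\lambda)$ be the least $\kappa\in[1,\infty]$ such that \eqref{up} holds whenever
\begin{equation}\label{adm}
|S||T|\le\lambda N\quad\text{and}\quad|S|,|T|\le N/3.
\end{equation}
If $N=m^2$ with $m\ge3$, the indicator of the subgroup $m\ZZ_N$ is its own Fourier transform, and so $\kappa_N(1)=\infty$. If $N$ is prime, then $\kappa_N(\lambda)$ is finite by Tao's theorem, which is part (ii) above. That theorem rests on Chebotar\"ev's result that no minor of the Fourier matrix vanishes, and this algebraic argument gives only a bound like $N^{N^2}$. The problem is whether the absence of subgroups also makes the uncertainty principle stable, that is, whether $\kappa_N(\lambda)$ stays bounded along the primes, and if so, how the bound grows with $\lambda$. Our first result answers both questions.

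\begin{thm}\label{main}
There is an absolute constant $C_0\ge10$ such that
\begin{equation}\label{main.eq}
\tfrac18e^{\lambda/6}\le\kappa_N(\lambda)\le e^{C_0\lambda}
\end{equation}
for all $\lambda\ge1$ and all primes $N\ge\exp(C_0\lambda^7)$.
\end{thm}

\begin{cor}\label{allprimes}
For every $\lambda\ge1$ and every prime $N$, we have $\kappa_N(\lambda)\le\exp\exp(C\lambda^7)$.
\end{cor}

On the real line, the analogue of \eqref{up} for sets of finite measure is due to Amrein and Berthier \cite{AB}, see also \cite{Be}, and Nazarov \cite{Na} proved it with the constant $Ce^{C|S||T|}$. Theorem \ref{main} is the counterpart of Nazarov's inequality for groups of prime order. In the finite setting, explicit constants for arbitrary sets are known in the range $|S||T|<N$ (\cite{DS,GJ,WW}), and much larger sets are allowed when they are chosen at random (\cite{CR,Tr}). In the other direction, Bandeira, Lewis and Mixon \cite{BLM} used discrete Gaussians to show that the linear bound in Tao's theorem has no robust version, and the same functions give the easy lower bound in \eqref{main.eq}. We know of no earlier upper bound for $\kappa_N(\lambda)$ that is independent of $N$, even for $\lambda=2$. Theorem \ref{main} gives the sharp exponent for $\lambda\le c(\log N)^{1/7}$. We do not know whether the upper bound in \eqref{main.eq} persists for larger $\lambda$.

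\bigskip

We apply Theorem \ref{main} to the $\ell^q$-minimization problem
\begin{equation}\label{lq}
\min\|\tilde{\bf x}\|_q\quad\text{subject to}\quad\|{\bf M}\tilde{\bf x}-{\bf z}\|_2\le\epsilon,
\end{equation}
where $0<q\le1$ and ${\bf M}$ is one of two deterministic matrices. One is the $N\times2N$ dictionary ${\bf D}=({\bf I}\ \ \cF^{-1})$ of spikes and sines. The other is the matrix ${\bf F}_T$ obtained from $\cF$ by deleting the rows in an arbitrary set $T$. Let $\sigma_s({\bf x})_q$ be the $\ell^q$-distance from ${\bf x}$ to the set of $s$-sparse vectors. Our second result is a stable recovery theorem for these matrices.

\begin{thm}\label{stable}
Let $N$ be a prime, $\lambda\ge1$, $1\le s\le N/24$, and
\begin{equation}\label{qcond}
0<q\le\frac1{2\log(16\kappa_N(\lambda))}.
\end{equation}
Assume either that ${\bf M}={\bf D}$ and $16s^2\le\lambda N$, or that ${\bf M}={\bf F}_T$, $|T|\le N/3$ and $8s|T|\le\lambda N$. If $\|{\bf Mx}-{\bf z}\|_2\le\epsilon$ and ${\bf x}^*$ solves \eqref{lq}, then
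$$
\|{\bf x}^*-{\bf x}\|_2\le s^{1/2-1/q}\sigma_s({\bf x})_q+12\kappa_N(\lambda)\epsilon.
$$
\end{thm}

It is known that $\ell^q$-minimization recovers all $s$-sparse vectors for some $q>0$ when sufficiently many columns of the matrix are always linearly independent (\cite{Ch,FL,Sun}). Sun \cite{Sun} showed, for real matrices, that $2s$ columns suffice. The exponent $q$ in these results depends on the conditioning of the matrix, so combining them with Proposition \ref{known}(ii) gives an exponent that depends on $N$. By Corollary \ref{allprimes}, the exponent and the noise amplification in Theorem \ref{stable} can be chosen to depend only on $\lambda$.

\bigskip

Say that ${\bf x}$ is {\em recovered} if it is the only solution of \eqref{lq} with ${\bf z}={\bf Mx}$ and $\epsilon=0$. Let $s_q(N)$ be the largest $s$ such that all $s$-sparse vectors are recovered for ${\bf M}={\bf D}$. Let $s_q(N,t)$ be the largest $s$ such that all $s$-sparse vectors are recovered for every ${\bf M}={\bf F}_T$ with $|T|\le t$. Our third result determines the order of these thresholds.

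\begin{thm}\label{threshold}
Let $N\ge5$ be a prime, $(\log N)^{-1/7}\le q\le1$ and $1\le t\le N/3$. Then
\begin{equation}\label{th1}
c\sqrt{N/q}\le s_q(N)\le C\sqrt{N/q}
\end{equation}
and
\begin{equation}\label{th2}
c\min\Big\{N,\frac N{qt}\Big\}\le s_q(N,t)\le C\min\Big\{N,\frac N{qt}\Big\}.
\end{equation}
\end{thm}

For $q=1$, recovery is guaranteed when $s<(1+\sqrt N)/2$ in \cite{DH} and when $s<(\sqrt2-1/2)\sqrt N$ in \cite{EB} for the matrix ${\bf D}$, and when $s<N/(2t)$ in \cite{DS} for the matrices ${\bf F}_T$. These guarantees pass to all $q<1$ by \cite{GN}, but they do not improve as $q$ decreases. When $N$ is a perfect square, the subgroup example gives $s_q(N)<\sqrt N$ for every $q$. For prime $N$, Theorem \ref{threshold} shows that a fixed exponent, independent of $N$, improves the classical thresholds by any prescribed constant factor. These statements concern global minimizers of \eqref{lq}, and we make no claim about computing them.

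\section{Proofs}

We use the projections $P_Sf=f_S$ and $Q_T=\cF^{-1}P_T\cF$, and the translations $\tau_rf(y)=f(y-r)$. The operator $Q_T$ is convolution with $k(y)=N^{-1}\sum_{\xi\in T}e(y\xi/N)$. Since $\|k\|_2^2=k(0)=|T|/N$, the operator norm and the Hilbert--Schmidt norm satisfy
\begin{equation}\label{hs}
\|Q_TP_S\|^2\le\|Q_TP_S\|_{\rm HS}^2=|S||T|/N.
\end{equation}
As $\cF$ is a symmetric matrix, $\|Q_TP_S\|=\|P_T\cF P_S\|$ is symmetric in $S$ and $T$. Also
$$
(1-\|Q_TP_S\|^2)^{1/2}\|f_S\|_2\le\|Q_{T^c}f_S\|_2\le\|\hat f_{T^c}\|_2+\|f_{S^c}\|_2,
$$
so that \eqref{up} holds with
\begin{equation}\label{kappa}
\kappa=2(1-\|Q_TP_S\|^2)^{-1/2}.
\end{equation}
We write $\|u\|_\TT$ for the distance from $u$ to $\ZZ$, and we fix $\beta=1/100$. We shall twice use that a ball of radius $\rho$ in $\RR^n$ can be covered by $(1+4\rho/\delta)^n$ sets of diameter at most $\delta$.

\subsection{Proof of Theorem \ref{main}}

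The upper bound is deduced from the following form of Tur\'an's lemma. What matters is that only the number of frequencies enters, and not their location.

\begin{thm}\label{nazarov}{\rm(Nazarov \cite{Na}; see also \cite{BSW})}
There is an absolute constant $A\ge1$ with the following property. If $p(u)=\sum_{j=1}^nc_je(m_ju)$ with $c_j\in\CC$ and $m_j\in\ZZ$, and if $E\subset[0,1)$ has Lebesgue measure $|E|\ge1/3$, then
$$
\int_0^1|p(u)|^2du\le e^{An(1-|E|)}\int_E|p(u)|^2du.
$$
\end{thm}

A trigonometric polynomial that is small at most points of $\ZZ_N$ need not be small between them, so Theorem \ref{nazarov} cannot be applied directly. We need four lemmas. The first three turn a function that is concentrated on $S$ and $T$ into one whose spectrum, after a dilation, lies in a short arc. The fourth treats such functions.

The first lemma plays the part of the Balog--Szemer\'edi--Gowers theorem \cite{Go}. Unlike that theorem, it has to preserve the concentration of the function up to an exponentially small error.

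\begin{lem}\label{sumset}
Let $L\ge10$ and $|S||T|\le LN$, and assume that $\|Q_TP_S\|^2\ge1-e^{-L}$. Then there are sets $Y,Z\subset S$ and a vector $b$ supported in $Z$ such that
$$
\|b\|_2=1,\qquad\|b-Q_Tb\|_2\le2e^{-L/2},
$$
and
$$
|Y|,|Z|\ge|S|/K,\qquad|Z-Y|\le K|S|,\qquad\text{where }K=\exp(CL^2\log L).
$$
\end{lem}

\begin{proof}
Put $\delta=e^{-L}$, and regard $H=P_SQ_TP_S$ as the matrix $(k(z-y))_{z,y\in S}$. Let $\mu_1\ge\mu_2\ge\cdots$ be its eigenvalues and $v_1,v_2,\ldots$ the corresponding orthonormal eigenvectors. The eigenvalues lie in $[0,1]$, and $\mu_1\ge1-\delta$. For $y\in S$,
\begin{equation}\label{diag}
\sum_j\mu_j|v_j(y)|^2=k(0)\le L/|S|.
\end{equation}
Hence $\sum_j\mu_j\le L$, and at most $2L$ eigenvalues exceed $1/2$. Set
$$
J_0=\{j:\mu_j\ge1-2\delta\},\qquad J_1=\{j:1/2<\mu_j<1-2\delta\},
$$
let $\nu=\lceil10L^2\rceil$, and define the polynomial
$$
R(u)=\Big(\frac u{\mu_1}\Big)^\nu\prod_{j\in J_1}\frac{u-\mu_j}{\mu_1-\mu_j}.
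$$
Then $R(\mu_1)=1$, $0\le R(\mu_j)\le1$ for $j\in J_0$, and $R(\mu_j)=0$ for $j\in J_1$. Every denominator in the product is at least $\delta$, and $\mu_1\ge3/4$. Therefore
$$
|R(u)|\le2u(2/3)^\nu\delta^{-2L}\le2ue^{-2L^2}\quad\text{for }0\le u\le1/2.
$$
Let $B(z,y)=\sum_{j\in J_0}R(\mu_j)v_j(z)\overline{v_j(y)}$. By \eqref{diag} and the Cauchy--Schwarz inequality, the entries of the matrix $R(H)$ satisfy
\begin{equation}\label{RB}
|R(H)(z,y)-B(z,y)|\le\frac{2Le^{-2L^2}}{|S|}\le\frac\delta{4|S|}.
\end{equation}

We now choose $Y$. By \eqref{diag}, the vectors $\phi(y)=|S|^{1/2}(v_j(y))_{j\in J_0}$ lie in a ball of radius $\sqrt{2L}$ in a space of real dimension at most $4L$. In particular $|v_1(y)|^2\le2L/|S|$. The set of $y\in S$ with $|v_1(y)|^2\ge1/(2|S|)$ carries at least half of $\|v_1\|_2^2$, so it has at least $|S|/(4L)$ elements. Cover the ball by $(1+32L/\delta)^{4L}$ sets of diameter at most $\delta/(4\sqrt{2L})$. By the pigeonhole principle there is a set $Y\subset S$ with $|Y|\ge e^{-CL^2}|S|$ on which $|v_1|^2\ge1/(2|S|)$ and whose image under $\phi$ lies in one of these sets. Then
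\begin{equation}\label{cell}
|B(z,y)-B(z,y')|\le\frac\delta{4|S|}\quad\text{for }z\in S\text{ and }y,y'\in Y.
\end{equation}

Next we choose $Z$ and $b$. Fix $y_0\in Y$ and let $w=B(\cdot,y_0)$. This vector lies in the span of the $v_j$ with $j\in J_0$. Thus
$$
\|w-Q_Tw\|_2^2=\|w\|_2^2-\langle Hw,w\rangle\le2\delta\|w\|_2^2,
$$
and $\|w\|_2\ge|v_1(y_0)|\ge(2|S|)^{-1/2}$. Put
$$
Z=\{z\in S:|w(z)|\ge\delta/|S|\},\qquad b=w_Z/\|w_Z\|_2.
$$
Since $\|w-w_Z\|_2\le\delta|S|^{-1/2}\le\sqrt2\,\delta\|w\|_2$, we obtain
$$
\|b-Q_Tb\|_2\le\frac{\sqrt{2\delta}+\sqrt2\,\delta}{1-\sqrt2\,\delta}\le2\sqrt\delta.
$$
By \eqref{hs}, $1/2\le\|Q_Tb\|_2^2\le L|Z|/|S|$, and so $|Z|\ge|S|/(2L)$.

It remains to bound $|Z-Y|$. Let $z\in Z$ and $y\in Y$. By \eqref{RB} and \eqref{cell}, $|R(H)(z,y)|\ge\delta/(2|S|)$. The polynomial $R$ has no constant term, its degree is at most $13L^2$, and the moduli of its coefficients sum to at most $(4/3)^\nu(2/\delta)^{2L}\le e^{CL^2}$. Hence
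$$
|H^i(z,y)|^2\ge e^{-CL^2}|S|^{-2}\quad\text{for some }1\le i\le13L^2.
$$
The entry $H^i(z,y)$ is a sum of $|S|^{i-1}$ products of $i$ values of $k$. By the Cauchy--Schwarz inequality,
$$
|H^i(z,y)|^2\le|S|^{i-1}\rho_i(z-y),
$$
where $\rho_i$ is the convolution of $i$ copies of $|k|^2$. The function $|S|^{i-1}\rho_i$ has sum at most $L^i/|S|$ over $\ZZ_N$. It is therefore at least $e^{-CL^2}|S|^{-2}$ at no more than $L^ie^{CL^2}|S|$ points. Summing over $i$ gives $|Z-Y|\le\exp(CL^2\log L)|S|$.
\end{proof}

The second lemma is an almost periodicity statement in operator norm. Its proof is a vector-valued version of the sampling argument of Croot and Sisask \cite{CS}.

\begin{lem}\label{period}
Let $L,K\ge1$ and $0<\eta\le1$. Assume that the nonempty sets $Y,Z\subset\ZZ_N$ satisfy $|Z||T|\le LN$, $|Z-Y|\le K|Z|$ and
\begin{equation}\label{Ybig}
\log|Y|\ge C\big(L^2\eta^{-4}\log K+L^3\eta^{-6}\log(2L/\eta)\big)
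\end{equation}
with a sufficiently large absolute constant $C$. Then there is $r\in\ZZ_N\setminus\{0\}$ such that $\|(I-\tau_r)Q_TP_Z\|\le\eta$.
\end{lem}

\begin{proof}
Let $w_1,\ldots,w_m\in\ell^2(Z)$ be orthonormal right singular vectors of $Q_TP_Z$ belonging to the singular values larger than $\eta/4$. By \eqref{hs}, $m\le16L/\eta^2$. On their orthogonal complement in $\ell^2(Z)$, the operator $(I-\tau_r)Q_T$ has norm at most $\eta/2$ for every $r$. So we may assume that $m\ge1$, and it is enough to find $r\ne0$ with
\begin{equation}\label{goal}
\|\Gamma-\tau_r\Gamma\|_2\le\eta/2,\qquad\text{where }\Gamma=(Q_Tw_1,\ldots,Q_Tw_m)\in\ell^2(\ZZ_N;\CC^m).
\end{equation}
Note that $\|\Gamma\|_2^2\le L$ by \eqref{hs}.

Put $W(z)=(w_1(z),\ldots,w_m(z))$, so that $\Gamma=\sum_{z\in Z}\tau_zk\otimes W(z)$. Let $M=\lceil128Lm/\eta^2\rceil$. For ${\bf z}=(z_1,\ldots,z_M)\in Z^M$ define
$$
\Gamma_{\bf z}=\frac{|Z|}M\sum_{i=1}^M\tau_{z_i}k\otimes W(z_i).
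$$
If ${\bf z}$ is uniformly distributed, then $\Gamma_{\bf z}$ is the average of $M$ independent vectors with mean $\Gamma$ and second moment $|Z|\,\|k\|_2^2\,m\le Lm$. Hence the expectation of $\|\Gamma_{\bf z}-\Gamma\|_2^2$ is at most $\eta^2/128$. Call ${\bf z}\in Z^M$ {\em good} if $\|\Gamma_{\bf z}-\Gamma\|_2\le\eta/8$. At least half of the tuples are good.

Subtracting $y\in Y$ from every entry of a good tuple gives an element of $(Z-Y)^M$, and there are at most $K^M|Z|^M$ such elements. So there is a tuple ${\bf u}=(u_1,\ldots,u_M)$ for which the set
$$
Y'=\{y\in Y:{\bf u}+y:=(u_1+y,\ldots,u_M+y)\text{ is good}\}
$$
has at least $|Y|/(2K^M)$ elements. For $y\in Y'$, the vector
$$
\tau_{-y}\Gamma_{{\bf u}+y}=\frac{|Z|}M\sum_{i=1}^M\tau_{u_i}k\otimes W(u_i+y)
$$
has norm at most $2\sqrt L$, and it lies in a subspace of complex dimension at most $mM$ that does not depend on $y$. Since $M\le CL^2\eta^{-4}$ and $mM\le CL^3\eta^{-6}$, the assumption \eqref{Ybig} gives $|Y'|>(1+32\sqrt L/\eta)^{2mM}$. Thus two distinct elements $y,y'\in Y'$ give vectors at distance at most $\eta/4$. Then
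$$
\|\tau_{-y}\Gamma-\tau_{-y'}\Gamma\|_2\le\eta/8+\eta/4+\eta/8,
$$
and \eqref{goal} holds with $r=y-y'$.
\end{proof}

The third lemma shows that an almost period of modest accuracy confines the spectrum up to an exponentially small error.

\begin{lem}\label{local}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $L\ge1$, assume that $\|(I-\tau_r)Q_TP_Z\|\le c_0L^{-1/2}$, and put
$$
T_0=\{\xi\in T:\|r\xi/N\|_\TT\le\beta\}.
$$
Then every vector $b$ supported in $Z$ satisfies
$$
\|b-Q_{T_0}b\|_2\le5\|b-Q_Tb\|_2+4e^{-L}\|b\|_2.
$$
\end{lem}

\begin{proof}
Define the absolute constants $\alpha,\Delta>0$ by $\alpha-\Delta=\sin^2(\pi\beta/2)$ and $\alpha+\Delta=\sin^2(\pi\beta)$. Let $n=\lceil L/(2\Delta^2)\rceil$ and
$$
\psi(u)=\sum_{\alpha n\le j\le n}\binom nj\sin^{2j}(\pi u)\cos^{2n-2j}(\pi u).
$$
This is a $1$-periodic trigonometric polynomial of degree at most $n$ with values in $[0,1]$. Hoeffding's inequality for the binomial distribution gives
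\begin{equation}\label{psi}
\psi(u)\le e^{-L}\ \text{ if }\|u\|_\TT\le\beta/2,\qquad\psi(u)\ge1-e^{-L}\ge\tfrac12\ \text{ if }\|u\|_\TT\ge\beta.
\end{equation}
Choose $c_0$ so that $c_0L^{-1/2}\le\beta(2n+1)^{-1/2}$ for all $L\ge1$.

Define $h$ by $\hat h(\xi)=\psi(r\xi/N)\hat b(\xi)$. Then $h$ is a linear combination of the vectors $\tau_{jr}b$ with $|j|\le n$, so it is supported in $Z'=\bigcup_{|j|\le n}(Z+jr)$. Let
$$
T_1=\{\xi\in T:\|r\xi/N\|_\TT>\beta/2\}.
$$
On $T_1$ the symbol of $I-\tau_r$ has modulus at least $2\sin(\pi\beta/2)\ge2\beta$. Hence $\|Q_{T_1}P_Z\|\le\frac12(2n+1)^{-1/2}$. Since $P_{Z'}\le\sum_{|j|\le n}P_{Z+jr}$ and $Q_{T_1}$ commutes with translations,
$$
\|Q_{T_1}P_{Z'}\|^2=\|Q_{T_1}P_{Z'}Q_{T_1}\|\le(2n+1)\|Q_{T_1}P_Z\|^2\le\tfrac14.
$$
Together with \eqref{psi}, this yields
\begin{align*}
\|h\|_2&\le\|Q_{T_1}h\|_2+\|Q_{T\setminus T_1}h\|_2+\|Q_{T^c}h\|_2\\
&\le\tfrac12\|h\|_2+e^{-L}\|b\|_2+\|b-Q_Tb\|_2.
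\end{align*}
By \eqref{psi} again,
$$
\|Q_{T\setminus T_0}b\|_2\le2\|h\|_2\le4e^{-L}\|b\|_2+4\|b-Q_Tb\|_2,
$$
and the lemma follows.
\end{proof}

The last lemma passes from $\ZZ_N$ to the circle by local polynomial approximation, as in proofs of the Logvinenko--Sereda theorem \cite{Ko}. The exceptional set grows only by a factor two, whatever the accuracy.

\begin{lem}\label{band}
Assume that $|S|\le N/3$, that $\hat g$ is supported in $T$, and that $\|\xi/N\|_\TT\le\beta$ for all $\xi\in T$. Then for every integer $d\ge1$,
$$
\|g\|_2\le\sqrt{6d}\;e^{A|S||T|/N}\big((4e)^d\|g_{S^c}\|_2+e^{-d}\|g\|_2\big).
$$
\end{lem}

\begin{proof}
Represent the elements of $T$ by integers in $[-\beta N,\beta N]$, and put
$$
G(u)=N^{-1/2}\sum_{\xi\in T}\hat g(\xi)e(u\xi/N),\qquad u\in\RR.
$$
This function has period $N$ and agrees with $g$ on the integers. Moreover
\begin{equation}\label{bern}
\int_0^N|G|^2=\|g\|_2^2,\qquad\int_0^N|G^{(j)}|^2\le(2\pi\beta)^{2j}\|g\|_2^2.
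\end{equation}
Call $y\in\{0,\ldots,N-1\}$ {\em regular} if at most $d$ of the integers $y,y+1,\ldots,y+2d-1$ belong to $S$ modulo $N$. These counts add up to $2d|S|$, so at most $2|S|$ values of $y$ are not regular. Let $E$ be the union of the intervals $[y,y+1)$ with $y$ regular. Then $|E|\ge N-2|S|\ge N/3$, and Theorem \ref{nazarov} gives
\begin{equation}\label{useN}
\|g\|_2\le e^{A|S||T|/N}\Big(\int_E|G|^2\Big)^{1/2}.
\end{equation}

Let $y$ be regular, and choose integers $y\le y_1<\cdots<y_d<y+2d$ that lie outside $S$ modulo $N$. We interpolate $G$ at these nodes by a polynomial of degree less than $d$. Since $|y_i-y_j|\ge|i-j|$, the moduli of the Lagrange basis polynomials have sum at most
$$
\sum_{i=1}^d\frac{(2d)^{d-1}}{(i-1)!\,(d-i)!}=\frac{(4d)^{d-1}}{(d-1)!}\le(4e)^d
$$
on $[y,y+2d]$. The interpolation error on this interval is at most $(2d)^d\max|G^{(d)}|/d!$, as one sees by applying the real remainder formula to ${\rm Re}(\omega G)$ for $|\omega|=1$. Therefore, for $u\in[y,y+1)$,
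\begin{equation}\label{lagr}
|G(u)|\le(4e)^d\max_{0\le j<2d}|g_{S^c}(y+j)|+(2e)^d\max_{[y,y+2d]}|G^{(d)}|.
\end{equation}
On an interval of length at least one, every smooth function $F$ satisfies $\max|F|^2\le\int(2|F|^2+|F'|^2)$. With \eqref{bern} this gives
$$
\sum_{y=0}^{N-1}\max_{[y,y+2d]}|G^{(d)}|^2\le6d\,(2\pi\beta)^{2d}\|g\|_2^2.
$$
Taking $L^2(E)$ norms in \eqref{lagr}, we obtain
$$
\Big(\int_E|G|^2\Big)^{1/2}\le\sqrt{2d}\,(4e)^d\|g_{S^c}\|_2+\sqrt{6d}\,(4\pi e\beta)^d\|g\|_2.
$$
Since $4\pi e\beta<e^{-1}$, the lemma follows from \eqref{useN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the upper bound. Let $S,T$ satisfy \eqref{adm}, and put
$$
d=\lceil\max\{11,2A\lambda\}\rceil,\qquad L=8d.
$$
Then $\lambda\le L\le C\lambda$. By \eqref{kappa}, it suffices to prove that $\|Q_TP_S\|^2<1-e^{-L}$ when $N\ge\exp(C_0\lambda^7)$ and $C_0$ is large enough. Suppose that this fails. By symmetry we may assume that $|T|\le|S|$, and then $|S|\ge\sqrt{N/2}$ by \eqref{hs}.

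Let $Y,Z,b$ and $K$ be given by Lemma \ref{sumset}. Then
$$
|Z-Y|\le K^2|Z|,\qquad\log|Y|\ge\tfrac12\log(N/2)-CL^2\log L.
$$
With $K^2$ in place of $K$ and $\eta=c_0L^{-1/2}$, the right-hand side of \eqref{Ybig} is at most $CL^6\log L$. So Lemma \ref{period} applies when $C_0$ is large, and it gives $r\ne0$ satisfying the hypothesis of Lemma \ref{local}. By that lemma, the function $g=Q_{T_0}b$ satisfies
$$
\|b-g\|_2\le10e^{-L/2}+4e^{-L}\le11e^{-4d}.
$$
As $b$ is a unit vector supported in $S$, it follows that
$$
\|g\|_2\ge\tfrac12,\qquad\|g_{S^c}\|_2\le22e^{-4d}\|g\|_2.
$$

Since $N$ is prime, $r$ is invertible modulo $N$; this is the only use of primality. The function $y\mapsto g(ry)$ has its Fourier transform supported in $rT_0$, and $\|\xi/N\|_\TT\le\beta$ for all $\xi\in rT_0$. We apply Lemma \ref{band} to this function and the sets $r^{-1}S$ and $rT_0$. Using $4e^{-3}<e^{-1}$, $A\lambda\le d/2$ and $d\ge11$, we get
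$$
1\le\sqrt{6d}\;e^{A\lambda}\big(22(4e^{-3})^d+e^{-d}\big)\le23\sqrt{6d}\;e^{-d/2}<1.
$$
This contradiction proves the upper bound.

\medskip

For the lower bound we use the periodized Gaussian
$$
\gamma(y)=\sum_{m\in\ZZ}e^{-\pi(y+mN)^2/N},
$$
which satisfies $\hat\gamma=\gamma$ by the Poisson summation formula. Represent $y\in\ZZ_N$ by an integer with $|y|\le N/2$. Since $(y+mN)^2\ge y^2+N^2(m^2-|m|)$, we have
$$
e^{-\pi y^2/N}\le\gamma(y)\le4e^{-\pi y^2/N}.
$$
For an integer $a\ge0$, let $I_a=\{y\in\ZZ_N:|y|\le a\}$. Comparison with an integral and the Poisson summation formula give, for all $q>0$,
\begin{equation}\label{gauss}
\sum_{y\in\ZZ,\,|y|>a}e^{-\pi qy^2/N}\le\sqrt{N/q}\;e^{-\pi qa^2/N},\qquad\sum_{y\in\ZZ}e^{-\pi qy^2/N}\ge\sqrt{N/q}.
\end{equation}
As $\|\gamma\|_2^2\ge\sum_{y\in\ZZ}e^{-2\pi y^2/N}$, the case $q=2$ shows that
$$
\|\gamma_{I_a^c}\|_2\le4e^{-\pi a^2/N}\|\gamma\|_2.
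$$
Let $a$ be the largest integer with $2a+1\le\sqrt{\lambda N}$. Since $N\ge36\lambda$, we have $a\ge\sqrt{\lambda N}/4$, and the sets $S=T=I_a$ satisfy \eqref{adm}. Taking $f=\gamma$ in \eqref{up} gives $\kappa_N(\lambda)\ge\frac18e^{\pi\lambda/16}\ge\frac18e^{\lambda/6}$.
\end{proof}

\subsection{Proof of Corollary \ref{allprimes}}

By Theorem \ref{main}, we need only consider primes $N<\exp(C_0\lambda^7)$, and for these it suffices to show that $\kappa_N(\lambda)\le2N^{N^2}$. Let $S,T$ satisfy \eqref{adm} with $n=|S|\ge1$. Choose $T'\subset T^c$ with $|T'|=n$, and let $V=(e(-y\xi/N))_{\xi\in T',y\in S}$. By Chebotar\"ev's theorem (see \cite{Tao}), $\det V$ is a nonzero algebraic integer in a field of degree $N-1$. By Hadamard's inequality, all its conjugates have modulus at most $N^{N/2}$. Its norm is a nonzero integer, so $|\det V|\ge N^{-N(N-2)/2}$. Since $\|V\|\le N$, the least singular value of $N^{-1/2}V$ is at least $N^{-N^2}$. Hence $1-\|Q_TP_S\|^2\ge N^{-2N^2}$, and \eqref{kappa} completes the proof. \qed

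\subsection{Proof of Theorem \ref{stable}}

We use the sorting argument of \cite{CRT} in its $\ell^q$ form \cite{FL,Sun}, where a small exponent compensates for poor conditioning. Write $\kappa=\kappa_N(\lambda)$. We first show that
\begin{equation}\label{robust}
\|{\bf h}\|_2\le3\kappa\big(\|{\bf h}_{\Lambda^c}\|_2+\|{\bf Mh}\|_2\big)
\end{equation}
for all vectors ${\bf h}$ and all index sets $\Lambda$ with $|\Lambda|\le8s$. For ${\bf M}={\bf F}_T$ this follows from \eqref{up} with $S=\Lambda$. For ${\bf M}={\bf D}$, write ${\bf h}=(f,v)$, and let $S$ and $T$ be the parts of $\Lambda$ in the two halves of the index set. Then $|S|+|T|\le8s\le N/3$ and $|S||T|\le16s^2\le\lambda N$. Since $\hat f=\cF{\bf Dh}-v$, we have
$$
\|f\|_2\le\kappa\big(\|f_{S^c}\|_2+\|v_{T^c}\|_2+\|{\bf Dh}\|_2\big),\qquad\|v\|_2\le\|f\|_2+\|{\bf Dh}\|_2.
$$
These two bounds and $\kappa\ge1$ give \eqref{robust}.

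Now let ${\bf h}={\bf x}^*-{\bf x}$, so that $\|{\bf Mh}\|_2\le2\epsilon$. Let $\Omega$ index $s$ entries of ${\bf x}$ of largest modulus, and put $\sigma=\sigma_s({\bf x})_q=\|{\bf x}_{\Omega^c}\|_q$. From $\|{\bf x}^*\|_q\le\|{\bf x}\|_q$ and the triangle inequality for $\|\cdot\|_q^q$, we get $\|{\bf h}_{\Omega^c}\|_q^q\le\|{\bf h}_\Omega\|_q^q+2\sigma^q$. By H\"older's inequality,
\begin{equation}\label{cone}
\|{\bf h}_{\Omega^c}\|_q\le4^{1/q}\big(s^{1/q-1/2}\|{\bf h}\|_2+\sigma\big).
\end{equation}
Let $\Lambda$ consist of $\Omega$ and the indices of $7s$ entries of ${\bf h}$ of largest modulus outside $\Omega$. Every entry of ${\bf h}_{\Lambda^c}$ has modulus at most $(7s)^{-1/q}\|{\bf h}_{\Omega^c}\|_q$, and so
\begin{equation}\label{tail}
\|{\bf h}_{\Lambda^c}\|_2\le(7s)^{1/2-1/q}\|{\bf h}_{\Omega^c}\|_q.
\end{equation}
Combining \eqref{robust}, \eqref{cone} and \eqref{tail} yields
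$$
\|{\bf h}\|_2\le3\sqrt7\,\kappa\,(4/7)^{1/q}\big(\|{\bf h}\|_2+s^{1/2-1/q}\sigma\big)+6\kappa\epsilon.
$$
Since $\log(7/4)>1/2$, the assumption \eqref{qcond} gives $(4/7)^{1/q}\le1/(16\kappa)$. The factor in front of the bracket is thus at most $1/2$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{threshold}}

We use the null space criterion (see \cite{GN}): all $s$-sparse vectors are recovered if and only if
\begin{equation}\label{nsp}
\|{\bf h}_\Omega\|_q<\|{\bf h}_{\Omega^c}\|_q\quad\text{whenever }{\bf Mh}=0,\ {\bf h}\ne0\text{ and }|\Omega|\le s.
\end{equation}

\medskip

{\em Lower bounds.} Every null vector satisfies $\|{\bf h}\|_\infty\le\mu\|{\bf h}\|_1$, with $\mu=N^{-1/2}$ for ${\bf D}$ and $\mu=t/N$ for ${\bf F}_T$. Since $\|{\bf h}\|_1\le\|{\bf h}\|_\infty^{1-q}\|{\bf h}\|_q^q$, it follows that $\|{\bf h}\|_\infty^q\le\mu\|{\bf h}\|_q^q$. Hence \eqref{nsp} holds for $s<1/(2\mu)$. In both cases $1/(2\mu)>1$, and so
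\begin{equation}\label{classical}
s_q(N)\ge\max\{1,\sqrt N/4\},\qquad s_q(N,t)\ge\max\{1,N/(4t)\}.
\end{equation}
This proves the lower bounds for $q>c_1:=1/(2C_0+6)$.

Let $q\le c_1$, and put $\lambda=c_1/q\ge1$. Then $C_0\lambda^7\le C_0c_1^7\log N\le\log N$. By Theorem \ref{main},
$$
2\log(16\kappa_N(\lambda))\le(2C_0+6)\lambda=1/q,
$$
so \eqref{qcond} holds. As $N\ge36\lambda$, Theorem \ref{stable} with $\epsilon=0$ gives
$$
s_q(N)\ge\big\lfloor\sqrt{\lambda N}/4\big\rfloor,\qquad s_q(N,t)\ge\Big\lfloor\min\Big\{\frac N{24},\frac{\lambda N}{8t}\Big\}\Big\rfloor.
$$
Together with \eqref{classical}, these are the lower bounds in \eqref{th1} and \eqref{th2}.

\medskip

{\em Upper bound in \eqref{th1}.} The vector $(\gamma,-\gamma)$ lies in the null space of ${\bf D}$. Let $a=\lceil\sqrt{N/q}\rceil$. If $a<N/2$, then by \eqref{gauss},
$$
\|\gamma_{I_a^c}\|_q^q\le4e^{-\pi}\sqrt{N/q}<(1-e^{-\pi})\sqrt{N/q}\le\|\gamma_{I_a}\|_q^q.
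$$
If $a\ge N/2$, then $I_a^c$ is empty. In either case \eqref{nsp} fails when $\Omega$ consists of the two copies of $I_a$. Hence $s_q(N)<4a+2\le10\sqrt{N/q}$.

\medskip

{\em Upper bound in \eqref{th2}.} Clearly $s_q(N,t)\le N$. Let $n=\lceil2/q\rceil$, so that $2\le nq\le3$. If $t<n$, then $N\le3N/(qt)$ and we are done. Otherwise put $m=\lfloor t/n\rfloor\ge qt/6$ and
$$
D(y)=\frac1m\sum_{j=0}^{m-1}e(jy/N),\qquad{\bf h}=D^n.
$$
The Fourier transform of ${\bf h}$ is supported in $T=\{0,\ldots,n(m-1)\}$, which has at most $t$ elements. Thus ${\bf F}_T{\bf h}=0$. We have $|D|\le1$ everywhere, $|D(y)|\ge2/\pi$ for $|y|\le N/(2m)$, and $|D(y)|\le N/(2m|y|)$ for $0<|y|\le N/2$. With $a=\lceil4N/m\rceil$, it follows that
$$
\|{\bf h}_{I_a^c}\|_q^q\le\sum_{y\notin I_a}|D(y)|^2\le\frac{N^2}{2m^2a}\le\frac N{8m}\le\Big(\frac2\pi\Big)^3\frac N{2m}\le\|{\bf h}_{I_a}\|_q^q.
$$
So \eqref{nsp} fails for $\Omega=I_a$, and $s_q(N,t)<2a+1\le11N/m\le66N/(qt)$. \qed

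\begin{thebibliography}{99}

\bibitem{AB} W. O. Amrein and A. M. Berthier, On support properties of $L^p$-functions and their Fourier transforms, {\em J. Funct. Anal.} {\bf 24} (1977), 258--267.

\bibitem{BLM} A. S. Bandeira, M. E. Lewis and D. G. Mixon, Discrete uncertainty principles and sparse signal processing, {\em J. Fourier Anal. Appl.} {\bf 24} (2018), 935--956.

\bibitem{Be} M. Benedicks, On Fourier transforms of functions supported on sets of finite Lebesgue measure, {\em J. Math. Anal. Appl.} {\bf 106} (1985), 180--183.

\bibitem{BSW} A. Borichev, M. Sodin and B. Weiss, Spectra of stationary processes on $\ZZ$, in {\em 50 Years with Hardy Spaces}, Oper. Theory Adv. Appl. {\bf 261}, Birkh\"auser, 2018, 141--157.

\bibitem{CR} E. J. Cand\`es and J. Romberg, Quantitative robust uncertainty principles and optimally sparse decompositions, {\em Found. Comput. Math.} {\bf 6} (2006), 227--254.

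\bibitem{CRT} E. J. Cand\`es, J. Romberg and T. Tao, Stable signal recovery from incomplete and inaccurate measurements, {\em Comm. Pure Appl. Math.} {\bf 59} (2006), 1207--1223.

\bibitem{Ch} R. Chartrand, Exact reconstruction of sparse signals via nonconvex minimization, {\em IEEE Signal Process. Lett.} {\bf 14} (2007), 707--710.

\bibitem{CS} E. Croot and O. Sisask, A probabilistic technique for finding almost-periods of convolutions, {\em Geom. Funct. Anal.} {\bf 20} (2010), 1367--1396.

\bibitem{DH} D. L. Donoho and X. Huo, Uncertainty principles and ideal atomic decomposition, {\em IEEE Trans. Inform. Theory} {\bf 47} (2001), 2845--2862.

\bibitem{DS} D. L. Donoho and P. B. Stark, Uncertainty principles and signal recovery, {\em SIAM J. Appl. Math.} {\bf 49} (1989), 906--931.

\bibitem{EB} M. Elad and A. M. Bruckstein, A generalized uncertainty principle and sparse representation in pairs of bases, {\em IEEE Trans. Inform. Theory} {\bf 48} (2002), 2558--2567.

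\bibitem{FL} S. Foucart and M.-J. Lai, Sparsest solutions of underdetermined linear systems via $\ell_q$-minimization for $0<q\le1$, {\em Appl. Comput. Harmon. Anal.} {\bf 26} (2009), 395--407.

\bibitem{GJ} S. Ghobber and P. Jaming, On uncertainty principles in the finite dimensional setting, {\em Linear Algebra Appl.} {\bf 435} (2011), 751--768.

\bibitem{Go} W. T. Gowers, A new proof of Szemer\'edi's theorem for arithmetic progressions of length four, {\em Geom. Funct. Anal.} {\bf 8} (1998), 529--551.

\bibitem{GN} R. Gribonval and M. Nielsen, Highly sparse representations from dictionaries are unique and independent of the sparseness measure, {\em Appl. Comput. Harmon. Anal.} {\bf 22} (2007), 335--355.

\bibitem{Ko} O. Kovrijkine, Some results related to the Logvinenko--Sereda theorem, {\em Proc. Amer. Math. Soc.} {\bf 129} (2001), 3037--3047.

\bibitem{Na} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, {\em Algebra i Analiz} {\bf 5} (1993), no. 4, 3--66; English translation in {\em St. Petersburg Math. J.} {\bf 5} (1994), 663--717.

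\bibitem{Sun} Q. Sun, Recovery of sparsest signals via $\ell^q$-minimization, {\em Appl. Comput. Harmon. Anal.} {\bf 32} (2012), 329--341.

\bibitem{Tao} T. Tao, An uncertainty principle for cyclic groups of prime order, {\em Math. Res. Lett.} {\bf 12} (2005), 121--127.

\bibitem{Tr} J. A. Tropp, On the linear independence of spikes and sines, {\em J. Fourier Anal. Appl.} {\bf 14} (2008), 838--858.

\bibitem{WW} A. Wigderson and Y. Wigderson, The uncertainty principle: variations on a theme, {\em Bull. Amer. Math. Soc.} {\bf 58} (2021), 225--261.

\end{thebibliography}

\end{document}
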